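\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\im}{\mathrm i}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\title{Failure of soliton resolution on open sets of potentials and data for the defocusing Nonlinear Schr\"odinger Equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that soliton resolution is false, even generically, for the defocusing mass supercritical nonlinear Schr\"odinger equation on $\R^2$ with a Schwartz potential. For an open set of potentials and an open set of initial data, the solution splits into a ground state, a free wave and a third part. The third part keeps a positive mass and spreads self-similarly at the rate $t^{1/4}(\log t)^{3/2}$. It is an internal mode of the ground state. Radiation damping pushes its eigenvalue towards the continuous spectrum, and this switches off the Fermi Golden Rule before the mode has decayed.
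\end{abstract}

\section{Introduction}

Our subject is the long time behavior of the nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
\im\partial_tu=Hu+g(|u|^2)u,\qquad (t,x)\in\R^{1+2},
\end{equation}
where $H=-\Delta+V$ and $V\in\mathcal S(\R^2,\R)$. The function $g\in C^\infty([0,\infty),\R)$ is mass supercritical and defocusing near zero:
\begin{equation}\label{g}
g(0)=g'(0)=0,\qquad g''(0)>0,\qquad |g^{(n)}(s)|\le C_n\la s\ra^{2-n}\quad(n\ge0).
\end{equation}
The model case is the defocusing quintic equation, $g(s)=s^2$. Equation \eqref{nls} is locally well-posed in $H^1$, conserves mass and energy, and propagates $H^2$ regularity \cite{Caz}.

For a defocusing NLS with a potential, the soliton resolution conjecture predicts
\begin{equation}\label{res}
u(t)=e^{-\im\theta(t)}Q+e^{\im t\Delta}u_++o_{H^1}(1)\qquad\text{as }t\to\infty,
\end{equation}
where $Q$ is zero or the profile of a standing wave. One allows for exceptional equations and exceptional data, but \eqref{res} is expected at least generically; see \cite{So,So2,T07,T08}. For small data in $\R^3$ it is a theorem, under spectral hypotheses and a Fermi Golden Rule (FGR) hypothesis \cite{TY,SW04,CM15,CM21}. In $\R^2$ there are results near ground states \cite{Mi,KZ,CT}. All of these works exclude a resonance at the edge of the continuous spectrum.

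For large radial data in dimension $d\ge5$, Tao \cite{T07,T08} proved that $u(t)-e^{\im t\Delta}u_+$ approaches a compact subset of $H^1$. In low dimension the general theorems give less: the part which does not scatter is only \emph{weakly localized}, and its mass could spread as far as $|x|\approx t^{1/2}$ \cite{T04,LS,SS}. Soffer and Wu \cite{SWu} asked whether such spreading occurs, and produced it by imposing an expanding time dependent potential. Spreading solitary waves are also known for critical focusing equations \cite{MP}, where they are rescaled solitons. For recent work on the formulation of the conjecture see \cite{HJW}, and see \cite{CHS} for a counterexample to its fixed profile version for the quintic wave equation.

We prove that spreading occurs for the autonomous defocusing equation \eqref{nls}, and that it survives perturbations of both the potential and the datum. Our potentials lie near a reference potential $V_0\in\mathcal S(\R^2,\R)$. We write $H_0=-\Delta+V_0$ and make two assumptions.

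\begin{assumption}\label{a1}
$H_0$ has exactly one negative eigenvalue $e_0$, with normalized eigenfunction $\phi_0>0$. The bounded solutions of $H_0\psi=0$ are the multiples of one function $\psi_0$, and $\psi_0(x)\to1$ as $|x|\to\infty$.
\end{assumption}

\begin{assumption}[FGR]\label{a2}
$\Gamma_0:=\Im\big((H_0-|e_0|-\im0)^{-1}\phi_0^3\psi_0^2,\ \phi_0^3\psi_0^2\big)>0$.
\end{assumption}

\begin{proposition}\label{p:ex}
There is a radial $V_0\in C_c^\infty(\R^2,\R)$ satisfying Assumptions \ref{a1} and \ref{a2}.
\end{proposition}

This is proved in Appendix \ref{app}. In our main result $K_0$ is the modified Bessel function, so that $\|K_0(|\cdot|)\|_{L^2(\R^2)}^2=\pi$.

\begin{theorem}\label{main}
Let $g$ satisfy \eqref{g} and let $V_0$ satisfy Assumptions \ref{a1} and \ref{a2}. There is an open set $\mathcal V\subset\mathcal S(\R^2,\R)$, with $V_0$ in its closure, with the following property. For each $V\in\mathcal V$ there are a standing wave $e^{-\im\omega t}Q$ of \eqref{nls}, with $Q>0$ and $\omega<0$, and a constant $c>0$, such that for all $m>\delta>0$ there is a nonempty open set
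\[
\mathcal U\subset\{u_0\in H^1\cap L^1:\ \|u_0-Q\|_{H^1}^2<m+\delta\}
\]
on which the following holds. For $u(0)\in\mathcal U$ the solution exists for $t\ge0$ and is bounded in $H^1$. There are $u_+\in H^1$, $m_+\in(m-\delta,m+\delta)$ and real functions $\theta,\gamma$ such that
\begin{equation}\label{asy}
\lim_{t\to\infty}\Big\|u(t)-e^{-\im\theta(t)}Q-e^{\im\gamma(t)}\sqrt{\frac{m_+}{\pi}}\,\frac1{R(t)}K_0\Big(\frac{|x|}{R(t)}\Big)-e^{\im t\Delta}u_+\Big\|_{L^2}=0,
\end{equation}
where
\[
R(t)=c\,m_+^{1/2}\,t^{1/4}(\log t)^{3/2}.
\]
Moreover, $\|Q\|_{H^1}\to0$ as $V\to V_0$.
\end{theorem}

The spreading term in \eqref{asy} cannot be absorbed into solitons or into radiation, even along a sequence of times.

\begin{corollary}\label{cor}
Let $u$ be as in Theorem \ref{main}, $v_+\in L^2$ and $t_n\to\infty$. Set $u_n=u(t_n)-e^{\im t_n\Delta}v_+$.
\begin{enumerate}
\item[(i)] There are no compact set $\mathcal K\subset L^2$ and integer $J$ such that $u_n=\sum_{j=1}^Je^{\im v_{j,n}\cdot x}q_{j,n}(\cdot-x_{j,n})+o_{L^2}(1)$ with $q_{j,n}\in\mathcal K$ and $v_{j,n},x_{j,n}\in\R^2$.
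\item[(ii)] If $g\ge0$, then $\liminf_n\operatorname{dist}_{L^2}(u_n,\mathbf S)>0$, where $\mathbf S$ is the set of all $q\in H^1$ solving $Hq+g(|q|^2)q=\lambda q$ for some $\lambda\le0$.
\end{enumerate}
\end{corollary}

\begin{remark}
The set $\mathcal U\cap\mathcal S$ is nonempty and open in $\mathcal S$. Hence no genericity condition on the potential and on a Schwartz datum implies \eqref{res}. The set $\mathcal V$ consists of all potentials near $V_0$ with two negative eigenvalues, and these have no resonance at zero. The resonance appears in the linearization at one point $Q$ of the branch of ground states, and perturbing $V$ only moves this point. For small $m$, the theorem shows that $Q$ is not asymptotically stable in the sense of \eqref{res}. But $m$ may also be large.
\end{remark}

\begin{remark}
The theorem concerns dimension two, and does not cover the mass critical case $g'(0)\neq0$. We do not claim that $\mathcal U$ is open in $H^1$. Our solutions converge locally in space to the orbit of $Q$, so they are consistent with the local attractor conjecture of \cite{CKK}.
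\end{remark}

Section \ref{s2} states two propositions, on the coordinates and on the linear theory. Section \ref{s3} deduces Theorem \ref{main} and Corollary \ref{cor} from them. The two propositions are proved in Sections \ref{s4} and \ref{s5}.

Here is the idea of the proof. After scaling, $Q$ is the member $Q_1$ of a family of ground states $Q_\mu$ of mass $\mu$. For $\mu<1$, $Q_\mu$ has an internal mode at distance $\kappa^2$ from the continuous spectrum, and $\log(1/\kappa)\approx(1-\mu)^{-1}$. The normalized eigenfunction is close to $\pi^{-1/2}\kappa K_0(\kappa|x|)$. So a mode of mass $m$ has amplitude $|b|\approx\sqrt m\,\kappa\log(1/\kappa)$ where the ground state lives. The FGR of \cite{Sig,BP,SW99} gives, up to errors,
\[
\dot\mu=\Gamma|b|^4,\qquad \dot m=O(|b|^4),\qquad\Gamma>0.
\]
Thus the mode loses mass no faster than a multiple of $\dot\mu$, and $\mu$ has very little room to increase. Eliminating $\mu$, we find $\dot\kappa\approx-m^2\kappa^5\log^6(1/\kappa)$, which is the law for $R=1/\kappa$. Since $\kappa^2t\to\infty$, the mode follows the eigenfunction adiabatically for all times. Heuristically, this is where the dimension enters. In $\R^3$ one would have $|b|^2\approx m\kappa$ and $\kappa\approx1/t$, which is too fast for the mode to stay bound.

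For linear equations with an externally driven eigenvalue near the threshold, see \cite{CJKN,Fe}. Here the mode drives its own eigenvalue. As in \cite{CM21}, we add to the mode its second order correction, subtract the explicit outgoing wave, and estimate the remainder $\xi$. The new difficulty is that the linear operator converges to a resonant one at the rate $1/\log t$, so it cannot be treated as a perturbation of its limit. To estimate $\xi(t)$ we freeze the operator at the final time $t$. Its local decay estimate loses logarithms in general, but not after time $\kappa^{-3}$, and this is enough.

\section{Coordinates and the reduced equation}\label{s2}

We write $(u,v)=\int u\bar v\,dx$, $\la u,v\ra=\Re(u,v)$, $\|\cdot\|_q=\|\cdot\|_{L^q}$, $L^q_s=\la x\ra^{-s}L^q$ and $H^k_s=\la x\ra^{-s}H^k$. We fix
\[
\eta=10^{-3},\qquad p=10^4,\qquad Z=L^p_{-1}\subset L^2_{-4}\cap L^4_{-4}.
\]
A map is called \emph{real} if it commutes with complex conjugation. Let $\mathfrak B$ be the space of real symmetric operators in $\mathcal L(L^2_{-4},L^2_4)$. It contains multiplication by $V$.

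Replacing $u$ by $\varepsilon u$, with $\varepsilon>0$ small, we turn \eqref{nls} into
\begin{equation}\label{nls2}
\im\partial_tu=Hu+F(u),\qquad F(u)=g(\varepsilon^2|u|^2)u.
\end{equation}
Set $\alpha=g''(0)\varepsilon^4/2$. By \eqref{g}, $|D^jF(u)|\lesssim_j\alpha|u|^{\max(5-j,0)}$. For bounded $u$ and $j\le3$ we also have $|D^j(F(u)-\alpha|u|^4u)|\lesssim\varepsilon^6|u|^{7-j}$.

For $V$ near $V_0$, let $e$ be the lowest eigenvalue of $H$, let $\phi>0$ be its normalized eigenfunction, and let $P=1-(\cdot,\phi)\phi$. In the next proposition $O(\alpha)$ and $o(\alpha)$ refer to $(V,\varepsilon)\to(V_0,0)$.

\begin{proposition}[Reduced equation]\label{p:red}
For $V$ near $V_0$ and $\varepsilon$ small, the following hold.
\begin{enumerate}
\item[(a)] There is a smooth family $(Q_\mu,\omega_\mu)\in H^2_{20}\times\R$, $\mu\in[\frac12,2]$, with $HQ_\mu+F(Q_\mu)=\omega_\mu Q_\mu$, $Q_\mu>0$, $\|Q_\mu\|_2^2=\mu$, $Q_\mu=\sqrt\mu\,\phi+O(\alpha)$ and $\omega_\mu=e+O(\alpha)$.
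\item[(b)] There is a smooth map $\Phi$ from a neighborhood of $(1,0)$ in $\R\times PL^2_{-20}$ to $H^1_{20}$, with $\Phi(\mu,0)=Q_\mu$, such that
\[
(\theta,\mu,w)\mapsto u=e^{-\im\theta}(\Phi(\mu,w)+w),\qquad\theta\in\R/2\pi\mathbb Z,
\]
is a diffeomorphism onto a neighborhood of $\{e^{-\im\theta}Q_1\}$ in $L^2_{-20}$. For $w\in L^2$ we have $\|u\|_2^2=\mu+\|w\|_2^2$.
\item[(c)] There are a smooth family $W_\mu=PW_\mu P\in\mathfrak B$, and real $C^5$ maps $\Theta=O(\|w\|_Z)$ and $N=O(\|w\|_Z^2)$ from a neighborhood of $(1,0)$ in $\R\times PZ$ to $\R$ and $PL^2_4$ respectively, with the following property. An $H^1$ solution of \eqref{nls2} in this neighborhood satisfies, with $\zeta=e^{-\im\theta}w$ and $H_\mu=H+W_\mu$,
\begin{gather}
\dot\theta=\omega_\mu+\Theta(\mu,w),\qquad\dot\mu=-2\Im(N(\mu,w),w),\label{mod}\\
\im\dot\zeta=H_\mu\zeta+e^{-\im\theta}N(\mu,w)+PF(\zeta).\label{zeta}
\end{gather}
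\item[(d)] $W_\mu$ is continuous in $\varepsilon$, and $W_\mu=3\alpha\mu^2P\phi^4P+o(\alpha)$ in $C^1([\frac12,2],\mathfrak B)$. The quadratic Taylor term $N_2(\mu;w)$ of $N$ at $w=0$ extends to a bounded quadratic map $PL^4_{-4}\to L^2_4$, smooth in $\mu$. In the norm of such maps,
\begin{equation}\label{N2}
N_2(\mu;w)=\alpha\mu^{3/2}P\big(\phi^3(3w^2+6|w|^2+\bar w^2)\big)+o(\alpha).
\end{equation}
\end{enumerate}
\end{proposition}

We now choose $\varepsilon$ so that $H_1$ is resonant. Let $P_\mu$ be the projection onto the continuous subspace of $H_\mu$, and let $R^+_\mu(\lambda)=(H_\mu-\lambda-\im0)^{-1}$.

\begin{proposition}[The threshold]\label{p:thr}
Let $\mathcal V$ be the set of those $V$ in a small open neighborhood of $V_0$ for which $H$ has two negative eigenvalues. Then $\mathcal V$ is open and $V_0\in\overline{\mathcal V}$. For $V\in\mathcal V$ one can choose $\varepsilon$, with $\varepsilon\to0$ as $V\to V_0$, so that the following hold for $\mu<1$ close to $1$. The constants are independent of $\mu$, and $o(1)$ refers to $\mu\uparrow1$.
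\begin{enumerate}
\item[(a)] $H_\mu$ has exactly two eigenvalues, $e$ and $-\kappa^2$, both simple. With $\ell=\frac1{2\pi}\log\frac1\kappa$ and some $\delta_1>0$,
\[
\ell^{-1}=(\delta_1+o(1))(1-\mu),\qquad\partial_\mu\kappa=-(2\pi\delta_1+o(1))\kappa\ell^2.
\]
\item[(b)] The eigenvalue $-\kappa^2$ has a real normalized eigenfunction $\chi=n\psi$, where $n=(2\sqrt\pi+o(1))\kappa\ell$, $|\partial_\mu n|\lesssim\kappa\ell^C$, and $\psi,\partial_\mu\psi$ are bounded in $Z$. Furthermore,
\begin{gather}
\|\chi\|_q+\|\partial_\mu\chi\|_q\lesssim\kappa^{1-2/q}\ell^C\qquad(1\le q\le p),\label{chi}\\
\|\chi-\pi^{-1/2}\kappa K_0(\kappa|\cdot|)\|_2+\|\nabla\chi\|_2=o(1).\label{shape}
\end{gather}
\item[(c)] $R_\mu^+(\lambda)\in\mathcal L(L^2_4,H^2_{-4})$ is $C^1$ in $\mu\le1$ and $\lambda\in[|e_0|/2,2|e_0|]$. As $V\to V_0$, it converges uniformly to $(H_0-\lambda-\im0)^{-1}$, and $\lim_{\mu\uparrow1}\psi$ converges to $\psi_0$ in $Z$.
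\item[(d)] For $\tau\ge0$ and $\|\beta\|_{C^2([0,\infty))}\le1$,
\begin{equation}\label{dec}
\|\beta(H_\mu)e^{-\im\tau H_\mu}P_\mu\|_{L^2_4\to L^2_{-4}}\lesssim
\begin{cases}
\la\tau\ra^{-1}\log^4(2+\tau)&\text{always},\\
\tau^{-1}&\text{if }\tau\ge\kappa^{-3},\\
\la\tau\ra^{-2}&\text{if }\beta=0\text{ on }[0,|e_0|/4],
\end{cases}
\end{equation}
and
\begin{equation}\label{dec1}
\|e^{-\im\tau H_\mu}P_\mu\|_{L^1\cap L^2\to L^2_{-4}}\lesssim\la\tau\ra^{-1}(\ell+\log(2+\tau))^C.
\end{equation}
\end{enumerate}
\end{proposition}

\section{Proof of the main theorem}\label{s3}

We fix $V\in\mathcal V$ and $\varepsilon$ as in Proposition \ref{p:thr}. We take the neighborhood defining $\mathcal V$ so small that $|\omega_\mu-e_0|\le|e_0|/4$ and that the number $\Gamma_1$ in \eqref{Gamma} below is positive. We also fix $m>0$.

It is convenient to prescribe the datum at a large time $T$. Define $\nu_T<1$ by $\kappa(\nu_T)=T^{-1/4}(\log T)^{-3/2}$. Let $\mathcal U_T$ be the set of $u\in H^1\cap L^1$ whose coordinates satisfy
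\[
|\theta|+|\mu-\nu_T|+\|w-\sqrt m\,\chi_{\nu_T}\|_{H^1\cap L^1}<T^{-2}.
\]
Since $\|\chi_{\nu_T}\|_Z\to0$ and $\Phi$ takes values in $H^1_{20}$, this set is nonempty and open in $H^1\cap L^1$ for large $T$. Let $u$ solve \eqref{nls2} with $u(T)\in\mathcal U_T$.

The parameter $\mu$ oscillates, so we follow the eigenfunction along an average $\nu$ of $\mu$:
\begin{equation}\label{nu}
\dot\nu=t^{-1/2}(\mu-\nu),\qquad\nu(T)=\nu_T.
\end{equation}
From now on $\kappa,\ell,n,\psi,\chi$ and $\omega$ are evaluated at $\nu(t)$. We set
\[
z=(\zeta,\chi),\qquad f=\zeta-z\chi=P_\nu\zeta,\qquad b=e^{\im\theta}nz,
\]
so that $w=b\psi+e^{\im\theta}f$. Since $N$ is real,
\[
N_2(\nu;b\psi)=\sum_{j=0}^2b^j\bar b^{2-j}G_j(\nu)
\]
with real valued $G_j\in PL^2_4$. For $j=0,1,2$ we put
\[
s_j=e^{-\im\theta}b^j\bar b^{2-j},\qquad\lambda_j=(2j-3)|\omega|,\qquad Y_j=R_\nu^+(\lambda_j)G_j.
\]
For $j=0,1$ the resolvent is the inverse of the positive operator $H_\nu-\lambda_j$ on $PL^2$, so $Y_0$ and $Y_1$ are real valued. By Proposition \ref{p:thr}, $G_j\in L^2_4$ and $Y_j\in H^2_{-4}$ are bounded together with their $\nu$-derivatives. Finally, let
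\begin{equation}\label{xi}
\tilde f=f+\sum_j\lambda_j^{-1}s_j(G_j,\chi)\chi,\qquad\xi=\tilde f+\sum_js_jY_j.
\end{equation}

\begin{theorem}[Main Estimates]\label{t:est}
There are $C_0,T_0$ such that, for $T\ge T_0$ and $u(T)\in\mathcal U_T$, the solution is defined for $t\ge T$, is bounded in $H^1$, and satisfies
\begin{gather}
C_0^{-1}\le t^{1/4}(\log t)^{3/2}\kappa\le C_0,\qquad\frac m2\le|z|^2\le2m,\qquad|\mu-\nu|\le\frac{t^{-1/2}}{\log t},\label{B1}\\
\|\xi\|_{L^2_{-4}}\le\rho(t):=t^{-1/2+\eta}\la t-T\ra^{-1/5},\qquad\|f\|_p\le t^{-1/2+2\eta}.\label{B2}
\end{gather}
Moreover, there are $m_+=m+O(1/\log T)$, $u_+\in H^1$ and $c=c(V,g)>0$ such that, as $t\to\infty$,
\begin{equation}\label{lim}
|z|^2\to m_+,\qquad c\,m_+^{1/2}t^{1/4}(\log t)^{3/2}\kappa\to1,\qquad\|f-e^{\im t\Delta}u_+\|_2\to0.
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
We have $u=e^{-\im\theta}\Phi(\mu,w)+z\chi+f$. By \eqref{B1} and \eqref{B2}, $\mu\to1$ and $\|w\|_Z\to0$, so $\Phi(\mu,w)\to Q_1$ in $H^1$. Now \eqref{shape} and \eqref{lim} give \eqref{asy}. By \eqref{shape}, $\|u(T)-Q_1\|_{H^1}^2\to m$ as $T\to\infty$, uniformly on $\mathcal U_T$. It remains to take $T$ large, translate time and undo the scaling. The last step gives $Q=\varepsilon Q_1$ and multiplies all masses by $\varepsilon^2$.
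\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Write $u_n=e^{-\im\theta(t_n)}Q+r_n$. The spreading term in \eqref{asy} concentrates at frequency zero, so it is asymptotically orthogonal to $e^{\im t\Delta}(u_+-v_+)$. Hence
\[
\|r_n\|_2^2\to m_++\|u_+-v_+\|_2^2>0,\qquad\sup_y\|r_n\|_{L^2(|x-y|<A)}\to0\quad\text{for every }A.
\]
A decomposition as in (i) would put all but an arbitrarily small part of the mass of $r_n$ into $J+1$ balls of fixed radius. This is impossible.

If (ii) fails, then along a subsequence $\|u_n-q_n\|_2\to0$, where $q_n\in\mathbf S$ has frequency $\lambda_n\le0$. We have
\[
\|\nabla q_n\|_2^2+\int(V+g(|q_n|^2))|q_n|^2dx=\lambda_n\|q_n\|_2^2.
\]
So $q_n$ is bounded in $H^1$ and $\lambda_n$ is bounded. Up to a subsequence and phases, $q_n\rightharpoonup Q$ in $H^1$, and the equation gives $\lambda_n\to\omega$. The lower limit of the left side is at least $\omega\|Q\|_2^2$. The right side tends to $\omega(\|Q\|_2^2+\lim\|r_n\|_2^2)$, which is smaller because $\omega<0$.
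\end{proof}

We turn to Theorem \ref{t:est}. We write $\Lambda$ for a power $(\log t)^C$ which may change from line to line. By \eqref{chi} and the definition of $\mathcal U_T$,
\begin{equation}\label{data}
\|f(T)\|_{H^1\cap L^1}\le T^{-1},\qquad\|\tilde f(T)\|_{H^1\cap L^1}\lesssim T^{-1/2}(\log T)^C.
\end{equation}
So \eqref{B1} and \eqref{B2} hold strictly at $t=T$. As long as they hold, $\nu<1$, the point $(\mu,w)$ stays well inside the neighborhoods of Proposition \ref{p:red}, and $u$ is bounded in $L^2\cap L^p$. Then $u$ is bounded in $H^1$ by conservation of energy. Thus \eqref{B1} and \eqref{B2} follow by continuity from the next proposition.

\begin{proposition}\label{p:boot}
There are $C_0>1$ and $T_0$ such that, if $T\ge T_0$ and \eqref{B1}, \eqref{B2} hold on $[T,T^*]$, then they hold there with strict inequalities.
\end{proposition}

We assume \eqref{B1} and \eqref{B2} on $[T,T^*]$. Implicit constants may depend on $V,g,m,C_0$, but not on $T$ or $T^*$. By Proposition \ref{p:thr}, \eqref{nu} and conservation of mass,
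\begin{equation}\label{sizes}
\begin{gathered}
n+|b|\lesssim t^{-1/4}(\log t)^{-1/2},\qquad|\dot\nu|\le(t\log t)^{-1},\qquad\|w\|_Z\lesssim t^{-1/4},\\
\|\zeta\|_2\lesssim1,\qquad\|\zeta\|_p\lesssim t^{-1/4+\eta},\qquad\|\tilde f-f\|_p\lesssim t^{-1+\eta}.
\end{gathered}
\end{equation}

\begin{lemma}\label{l:eq}
There is a real function $a(\nu)$, bounded with its derivative, such that
\begin{gather}
\dot b=\im(\omega+a(\nu)\Re b)b+O(t^{-3/4+2\eta}),\qquad\im\dot s_j=\lambda_js_j+O(t^{-3/4}),\label{bs}\\
\im\partial_t\tilde f=H_\nu\tilde f+\sum_js_jG_j+\mathcal R,\qquad\|\mathcal R\|_{L^1\cap L^2}\lesssim t^{-3/4+4\eta}.\label{ft}
\end{gather}
\end{lemma}

\begin{proof}
Write \eqref{zeta} as $\im\dot\zeta=H_\nu\zeta+\mathcal N$, where
\[
\mathcal N=(W_\mu-W_\nu)\zeta+e^{-\im\theta}N(\mu,w)+PF(\zeta).
\]
The first term is $O(t^{-3/4})$ in $L^2_4$. The second is $\sum s_jG_j+O(t^{-3/4+2\eta})$ in $L^2_4$. Interpolating between $L^2$ and $L^p$, we get $\|F(\zeta)\|_1\lesssim\|\zeta\|_p^3$ and $\|F(\zeta)\|_2\lesssim\|\zeta\|_p^4$. Hence
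\[
\mathcal E:=\mathcal N-\sum_js_jG_j=O(t^{-3/4+3\eta})\ \text{ in }L^1\cap L^2,\qquad(\mathcal N,\chi)=O(t^{-3/4}).
\]
Since $(\chi,\partial_\nu\chi)=0$,
\begin{align}
\im\dot z&=-\kappa^2z+(\mathcal N,\chi)+\im\dot\nu(f,\partial_\nu\chi),\label{z}\\
\im\dot f&=H_\nu f+\mathcal N-(\mathcal N,\chi)\chi-\im\dot\nu(f,\partial_\nu\chi)\chi-\im\dot\nu z\,\partial_\nu\chi.\label{f}
\end{align}
By \eqref{z}, $\frac d{dt}(nz)=O(t^{-3/4})$. Since $\Theta(\mu,\bar w)=\Theta(\mu,w)$, Taylor's formula gives $\dot\theta=\omega+a(\nu)\Re b+O(t^{-1/2+2\eta})$. These two facts imply \eqref{bs}.

By \eqref{chi}, the last two terms of \eqref{f} are $O(\Lambda t^{-3/4})$ in $L^1\cap L^2$, and
\[
\|(\mathcal E,\chi)\chi\|_{L^1\cap L^2}\le\|\mathcal E\|_{p'}\|\chi\|_p\|\chi\|_{L^1\cap L^2}\lesssim t^{-3/4+4\eta}.
\]
Finally, $(G_j,\chi)\chi$ and its $\nu$-derivative are $O(\Lambda)$ in $L^1\cap L^2$. So \eqref{bs} gives
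\[
(\im\partial_t-H_\nu)(\tilde f-f)=\sum_js_j(G_j,\chi)\chi+O(\Lambda t^{-3/4})\quad\text{in }L^1\cap L^2.
\]
Adding this to \eqref{f}, we obtain \eqref{ft}.
\end{proof}

The next lemma improves \eqref{B2}. It is the only place where the second bound in \eqref{dec} is used.

\begin{lemma}\label{l:xi}
We have $\|\xi\|_{L^2_{-4}}\lesssim\rho(t)/\log T$ and $\|f\|_p\lesssim t^{-1/2+3\eta/2}$.
\end{lemma}

\begin{proof}
Fix $t$, and let a star denote evaluation at $\nu(t)$. Put $E(\tau)=e^{-\im\tau H_*}P_*$ and
\[
S_j(s)=s_j(s)\big(G_j(\nu(s))-(W_{\nu(s)}-W_*)Y_j(\nu(s))\big).
\]
Since $P_*\tilde f(t)=f(t)$, \eqref{xi} and \eqref{ft} give
\begin{equation}\label{duh}
f(t)=E(t-T)\tilde f(T)-\im\int_T^tE(t-s)\Big(\sum_jS_j+(W_{\nu(s)}-W_*)\xi+\mathcal R\Big)(s)\,ds.
\end{equation}
We estimate each term in $L^2_{-4}$. Set
\[
\rho_1(t)=\Lambda\big(t^{-3/4+4\eta}+T^{-1/2}\la t-T\ra^{-1}\big).
\]
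Since $T\la t-T\ra\gtrsim t$, we have $\rho_1\lesssim t^{-\eta/2}\rho$. By \eqref{dec1}, \eqref{data} and \eqref{ft}, the terms containing $\tilde f(T)$ and $\mathcal R$ are $O(\rho_1)$.

\emph{The oscillating terms.} Drop the index $j$. In $L^2_4$ we have $S=O(s^{-1/2})$ and $\dot S+\im\lambda S=O(s^{-3/4})$. Also $|\dot\lambda|\lesssim s^{-1}$ and $|\lambda|\ge\frac34|e_0|$. We claim that
\begin{equation}\label{osc}
-\im\int_T^tE(t-s)S(s)\,ds=-R_*^+(\lambda(t))P_*S(t)+O(\rho_1).
\end{equation}
Take a smooth function $\beta$ equal to $1$ on $[0,|e_0|/4]$ and to $0$ on $[|e_0|/2,\infty)$. Put $\beta_\lambda(x)=\beta(x)/(x-\lambda)$. Then
\begin{multline}\label{ibp}
\frac d{ds}\big[E(t-s)\beta_\lambda(H_*)S\big]=\im E(t-s)\beta(H_*)S\\
+E(t-s)\big(\beta_\lambda(H_*)(\dot S+\im\lambda S)+\dot\lambda\,\partial_\lambda\beta_\lambda(H_*)S\big).
\end{multline}
Integrating and using the first bound in \eqref{dec}, we obtain \eqref{osc} with the factor $\beta(H_*)$ inserted on both sides.

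For the factor $1-\beta(H_*)$, put $\tau=t-s$. We have
\[
\|S(s)-e^{\im\lambda(t)\tau}S(t)\|_{L^2_4}\lesssim\tau t^{-3/4}.
\]
Indeed, for $\tau\le t^{1/4}$ this follows from the differential inequality for $S$, and for $\tau\ge t^{1/4}$ from $S=O(s^{-1/2})$. By the third bound in \eqref{dec}, replacing $S(s)$ by $e^{\im\lambda(t)\tau}S(t)$ costs $O(t^{-3/4}\log t)$. Extending the integral to $0<\tau<\infty$ costs $O(t^{-1/2}\la t-T\ra^{-1})$. The resulting expression is $-R_*^+(\lambda(t))(1-\beta(H_*))P_*S(t)$. This proves \eqref{osc}.

Now $S_j(t)=s_jG_j$. The function $s_j(Y_j-R_*^+(\lambda_j)P_*G_j)$ is a bounded multiple of $s_j(G_j,\chi)\chi$, hence $O(t^{-1})$. The same bound holds for $\tilde f-f$. So \eqref{xi}, \eqref{duh} and \eqref{osc} yield
\[
\xi(t)=-\im\int_T^tE(t-s)(W_{\nu(s)}-W_*)\xi(s)\,ds+O(\rho_1).
\]

\emph{The remaining integral.} By \eqref{sizes},
\[
\|W_{\nu(s)}-W_*\|_{\mathfrak B}\lesssim\frac{\log(t/s)}{\log T}\lesssim\frac{t-s}{t^{9/10}s^{1/10}\log T}.
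\]
For $t-s\le t^{7/8}$ this is $O(t^{-1/8})$. By the first bound in \eqref{dec}, this range contributes $O(\Lambda t^{-1/8}\rho(t))$. For $t-s\ge t^{7/8}$ the second bound in \eqref{dec} applies, because $t^{7/8}\ge\kappa_*^{-3}$. This range contributes at most a constant times
\[
\frac{t^{-9/10}}{\log T}\int_T^ts^{-3/5+\eta}\la s-T\ra^{-1/5}ds\lesssim\frac{\rho(t)}{\log T},
\]
as one checks separately for $t\le2T$ and $t\ge2T$. The bound on $\xi$ follows.

\emph{The $L^p$ bound.} Write \eqref{ft} as
\begin{equation}\label{free}
\im\partial_t\tilde f+\Delta\tilde f=\sum_js_j\big(G_j-(V+W_\nu)Y_j\big)+(V+W_\nu)\xi+\mathcal R.
\end{equation}
The right side is $O(t^{-1/2+\eta})$ in $L^{p'}$. We use $\|e^{\im\tau\Delta}\|_{L^{p'}\to L^p}\lesssim\tau^{-1+2/p}$, the embedding $H^1\subset L^p$ and \eqref{data}. They give $\|\tilde f\|_p\lesssim t^{-1/2+\eta+2/p}$. Since $2/p<\eta/2$, the bound on $f$ follows from \eqref{sizes}.
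\end{proof}

We now derive the FGR. The errors will be of size
\[
r(t):=t^{-1+2\eta}\la t-T\ra^{-1/15}.
\]
Note that $t^{-5/4+4\eta}\lesssim r(t)$ and $\int_T^\infty r\,dt\lesssim T^{-1/20}$.

\begin{lemma}\label{l:fgr}
There are functions $\tilde\mu=\mu+O(t^{-3/4})$ and $\tilde m=|z|^2+O(t^{-3/4})$ such that
\begin{equation}\label{fgr}
\frac{d\tilde\mu}{dt}=\Gamma(\nu)|b|^4+O(r),\qquad\frac{d\tilde m}{dt}=O(|b|^4+r).
\end{equation}
The function $\Gamma$ is Lipschitz and depends only on $V$ and $g$. As $V\to V_0$,
\begin{equation}\label{Gamma}
\Gamma_1:=\lim_{\nu\uparrow1}\Gamma(\nu)=18\alpha^2(\Gamma_0+o(1))>0.
\end{equation}
\end{lemma}

\begin{proof}
Let $w_2=-\sum_jb^j\bar b^{2-j}Y_j$. We have $\|\xi\|_{L^p_{-4}}\lesssim t^{-1/2+2\eta}$. Interpolating with \eqref{B2}, we obtain
\[
w=b\psi+w_2+O\big(t^{-1/2+2\eta}\la t-T\ra^{-1/15}\big)\quad\text{in }L^2_{-4}\cap L^4_{-4}.
\]
Let $M_3$ and $M_4$ be the cubic and quartic Taylor terms of $w\mapsto-2\Im(N(\nu,w),w)$. By \eqref{mod},
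\begin{equation}\label{mu}
\dot\mu=M_3(b\psi)+M_4(b\psi)+DM_3(b\psi)w_2+O(r).
\end{equation}
The three main terms are polynomials in $(b,\bar b)$. Their coefficients are functions of $\nu$, bounded with their derivatives. Since $N$ is real, $M_3(b\psi)$ and $M_4(b\psi)$ are imaginary parts of polynomials with real coefficients. The same holds for the contributions of $Y_0$, $Y_1$ and $\Re Y_2$ to the third term. None of these contains the monomial $|b|^4$. So the coefficient $\Gamma(\nu)$ of $|b|^4$ in \eqref{mu} is its coefficient in $DM_3(b\psi)(-\im b^2\Im Y_2)$.

By \eqref{N2},
\[
M_3(w)=2\alpha\nu^{3/2}\Im\int\phi^3(3|w|^2w+w^3)\,dx+o(\alpha),\qquad G_2=3\alpha\nu^{3/2}P(\phi^3\psi^2)+o(\alpha).
\]
In the explicit integral, only the variation of the factor $\bar w$ produces $|b|^4$. Hence
\[
\Gamma(\nu)=6\alpha\nu^{3/2}\int\phi^3\psi^2\,\Im Y_2\,dx+o(\alpha^2).
\]
Now \eqref{Gamma} follows from Proposition \ref{p:thr}(c) and Assumption \ref{a2}.

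Next we remove the other monomials. For a coefficient $h(\nu)$ and $j\ne k$, \eqref{bs} gives
\[
\frac d{dt}\,\frac{h\,b^j\bar b^k}{\im(j-k)\omega}=h\,b^j\bar b^k\Big(1+\frac a\omega\Re b\Big)+O\big(t^{-(j+k+2)/4+2\eta}\big).
\]
If $j+k=4$, the monomial is therefore the derivative of an $O(t^{-1})$ function, up to $O(r)$. If $j+k=3$ and $h$ is real, then $\Im(h\,b^j\bar b^k)$ is the derivative of an $O(t^{-3/4})$ function, up to $O(r)$ and the quartic polynomial $-\frac{ha}\omega\Im(b^j\bar b^k\Re b)$. The latter is again the imaginary part of a polynomial with real coefficients. So it has no $|b|^4$ term, and we remove it in turn. This proves the first part of \eqref{fgr}.

For the second part, \eqref{z} gives
\[
\frac12\frac d{dt}|z|^2=\Im(N(\mu,w),b\psi)+\Im((W_\mu-W_\nu)f,z\chi)+\Im(F(\zeta),z\chi)+\dot\nu\la f,z\,\partial_\nu\chi\ra.
\]
The first term is treated exactly like $\dot\mu$. It is the derivative of an $O(t^{-3/4})$ function, up to $O(|b|^4+r)$. The second term is $O(t^{-5/4+2\eta})$. The third equals $\Im\int g(\varepsilon^2|\zeta|^2)f\bar z\chi\,dx$. So the last two terms are bounded by a constant times
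\[
\|f\|_p\|\chi\|_{5p'}^5+\|f\|_{10}^5+|\dot\nu|\,\|f\|_p\|\partial_\nu\chi\|_{p'}\lesssim t^{-5/4+3\eta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:boot}]
Lemma \ref{l:xi} improves \eqref{B2} for large $T$. Since $|b|^4\lesssim t^{-1}(\log t)^{-2}$, \eqref{fgr} gives
\begin{equation}\label{mass}
|z|^2=m+O(1/\log T).
\end{equation}
By \eqref{nu} and \eqref{fgr}, the function $y=\tilde\mu-\nu$ satisfies
\[
\dot y=-t^{-1/2}y+O\big(t^{-1}(\log t)^{-2}+r\big),\qquad y(T)=O(T^{-3/4}).
\]
Integrating against $e^{-2(\sqrt t-\sqrt s)}$, we find $|y|\lesssim t^{-1/2}(\log t)^{-2}+t^{-8/15+2\eta}$. This improves the bound on $\mu-\nu$.

It remains to treat $\kappa$. Regard $\mathcal Y=\kappa^{-4}\ell^{-6}$ as a function of the parameter. By Proposition \ref{p:thr}, $\mathcal Y'=(128\pi^3\delta_1+o(1))n^{-4}$. Since $|\tilde\mu-\nu|\lesssim t^{-1/2}$ and $1-\nu\gtrsim1/\log t$, the values of $\kappa,\ell,n$ at $\tilde\mu$ and at $\nu$ have ratio $1+o(1)$. Here $o(1)\to0$ as $t\to\infty$, uniformly in $T$ and $T^*$ for fixed $C_0$. With $c_1=128\pi^3\delta_1\Gamma_1$ we obtain
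\begin{equation}\label{Y}
\frac d{dt}\mathcal Y(\tilde\mu)=(c_1+o(1))|z|^4+O(\Lambda\,t\,r).
\end{equation}
The integral of the last term over $[T,t]$ is $O(t^{19/20})$. Also $\ell=(1+o(1))\frac{\log t}{8\pi}$, and so $\mathcal Y(\nu_T)=((8\pi)^6+o(1))T$. Thus, for $T\ge T_0(C_0)$, the ratio $\mathcal Y(\nu)/t$ lies between two positive constants \emph{independent of} $C_0$. The same is then true of
\[
t^{1/4}(\log t)^{3/2}\kappa=(t/\mathcal Y)^{1/4}(\ell^{-1}\log t)^{3/2}.
\]
We conclude by choosing first $C_0$ and then $T_0$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t:est}]
All the estimates now hold on $[T,\infty)$. By \eqref{fgr} and \eqref{mass}, $|z|^2$ has a limit $m_+=m+O(1/\log T)$. By \eqref{Y}, $\mathcal Y(\nu)/t\to c_1m_+^2$. This is the second limit in \eqref{lim}, with $c=c_1^{1/4}(8\pi)^{-3/2}$.

For the third limit we use \eqref{free}. For $t\ge2T$ its last two terms are $O(t^{-7/10+\eta})$ in $L^1\cap L^2$. So they belong to the dual Strichartz space $L^{3/2}_tL^{6/5}_x$.

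Each remaining term $S$ belongs to $L^2_tL^2_4$, because $|b|^4$ is integrable. Hence $\int^\infty e^{-\im s\Delta}(1-\beta(-\Delta))S\,ds$ converges in $L^2$, by the dual of Kato's smoothing estimate away from frequency zero. For $\beta(-\Delta)S$ we integrate by parts as in \eqref{ibp}, with $-\Delta$ in place of $H_*$. The boundary terms are $O(t^{-1/2})$ in $L^2$. The new source is $O(t^{-3/4})$ in $L^1\cap L^2$, so it also belongs to $L^{3/2}_tL^{6/5}_x$.

Thus $e^{-\im t\Delta}\tilde f(t)$ converges in $L^2$. Finally, $\|\tilde f-f\|_2\to0$, and the limit is in $H^1$ because $f$ is bounded in $H^1$.
\end{proof}

\section{The threshold and proof of Proposition \ref{p:thr}}\label{s4}

We study $H_U=-\Delta+U$ for $U$ in a small ball of $\mathfrak B$ around $V_0$. Threshold expansions for a fixed potential are classical \cite{JN}, and so is the exponential smallness of an eigenvalue near the threshold \cite{Sim,KS}. Time decay for a fixed resonant potential is proved in \cite{EG}. We need versions which are uniform in $U$.

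\medskip\noindent\emph{The resolvent near zero.}
For $\Re k\ge0$ and $0<|k|<1$, the kernel of $(-\Delta+k^2)^{-1}$ is $K_0(k|x-y|)/2\pi$. Write
\[
(-\Delta+k^2)^{-1}=\ell(k)\,1\otimes1+\mathcal G(k),\qquad\ell(k)=-\frac{\log k}{2\pi},
\]
where $(v_1\otimes v_2)h=v_1\int v_2h$. With $\gamma_E$ denoting Euler's constant, $\mathcal G(0)$ has kernel $-(\log\frac{|x-y|}2+\gamma_E)/2\pi$.

The function $\mathsf k(s)=K_0(s)+\log\frac s2+\gamma_E$ satisfies $|(s\partial_s)^j\mathsf k|\lesssim|s|^{3/2}$ for $\Re s\ge0$ and $j\le2$. Hence
\begin{equation}\label{G}
\mathcal G(k)=\mathcal G(0)+O_2(|k|)\quad\text{in }\mathcal L(L^2_4,L^2_{-4}).
\end{equation}
Here $O_2$ means that the bound persists after applying $k\partial_k$ once or twice. For $s>0$ and $j\le1$ we also have $|(s\partial_s)^j\mathsf k|\lesssim s^{1/2}$. The operator $\mathcal G(0)$ is bounded from $L^2_4$ to $Z$, and for real $k$ we get
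\begin{equation}\label{GZ}
\|\mathcal G(k)-\mathcal G(0)\|_{L^2_4\to Z}+\|k\partial_k\mathcal G(k)\|_{L^2_4\to Z}\lesssim k^{1/2}.
\end{equation}

\begin{lemma}\label{l:inv}
The operator $1+\mathcal G(0)V_0$ is invertible on $L^2_{-4}$. Moreover, $(1+\mathcal G(0)V_0)\psi_0=1$ and $\int V_0\psi_0=0$.
\end{lemma}

\begin{proof}
For $h\in L^2_4$ we have $\mathcal G(0)h=-\frac1{2\pi}(\log\frac{|x|}2+\gamma_E)\int h+o(1)$ at infinity. The function $(1+\mathcal G(0)V_0)\psi_0$ is harmonic and grows at most logarithmically, so it is constant. Since $\psi_0\to1$, the constant is $1$ and $\int V_0\psi_0=0$.

The operator $\mathcal G(0)V_0$ is compact, so it suffices to show injectivity. Let $(1+\mathcal G(0)V_0)y=0$. Then $H_0y=0$, and by the symmetry of $\mathcal G(0)$,
\[
\int V_0y=\int V_0y\,(1+\mathcal G(0)V_0)\psi_0=\int V_0\psi_0\,(1+\mathcal G(0)V_0)y=0.
\]
So $y$ is bounded and tends to $0$ at infinity. Assumption \ref{a1} gives $y=0$.
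\end{proof}

Fix a small $k_0>0$, and then take the ball in $\mathfrak B$ small depending on $k_0$. For $|k|\le k_0$ define
\[
\psi(k,U)=(1+\mathcal G(k)U)^{-1}1,\qquad d(k,U)=\int U\psi(k,U),\qquad\delta(U)=-d(0,U).
\]
Then $\delta(V_0)=0$. The derivative of $d$ in the direction $U'\in\mathfrak B$ is $\int\psi\,U'\psi$. Solving $y=(-\Delta+k^2)^{-1}(h-Uy)$ for $y$, we find
\begin{equation}\label{R}
(H_U+k^2)^{-1}=(1+\mathcal G(k)U)^{-1}\mathcal G(k)+\frac{\psi\otimes\psi}{D},\qquad D=\frac1{\ell(k)}+d(k,U).
\end{equation}
The same computation with $h=0$ shows that $-k^2$, for $0<k\le k_0$, is an eigenvalue exactly when $D=0$. Its eigenspace is then spanned by
\begin{equation}\label{eig}
\psi=-(-\Delta+k^2)^{-1}U\psi=1-\mathcal G(k)U\psi.
\end{equation}

For real $k$ we have $k\partial_kD=(2\pi\ell(k)^2)^{-1}+O(k)>0$, $D(0+)=-\delta(U)$ and $D(k_0)>0$. So $D$ has one zero $\kappa$ if $\delta(U)>0$, and none otherwise. Below $-k_0^2$ there is exactly one simple eigenvalue, by perturbation from $H_0$.

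For $|\arg k|\ge\pi/4$ we have
\begin{equation}\label{D}
|D|\ge|\Im\ell(k)^{-1}|-C|k|\gtrsim|\ell(k)|^{-2}.
\end{equation}
So $k^2(H_U+k^2)^{-1}\to0$ along $\arg k=\pi/4$, and zero is not an eigenvalue. We also note that $H$ has no resonance if $\delta(V)\ne0$. Indeed, as in Lemma \ref{l:inv}, a bounded solution of $Hy=0$ is a multiple of $\psi(0,V)$ with $\int Vy=0$.

\medskip\noindent\emph{The choice of $\varepsilon$ and proof of} (a).
Near $V_0$ we have $\mathcal V=\{V:\delta(V)>0\}$. This set is open. It contains $V_0-se^{-|x|^2}$ for small $s>0$, by the formula for the derivative of $d$.

Put $U_\mu=V+W_\mu$ and $I_0=\int\phi_0^4\psi_0^2>0$. Since $(\psi_0,\phi_0)=0$, Proposition \ref{p:red}(d) gives, as $(V,\varepsilon)\to(V_0,0)$,
\[
\delta(U_1)=\delta(V)-3\alpha(I_0+o(1)),\qquad\delta_1:=-\partial_\mu\delta(U_\mu)|_{\mu=1}=6\alpha(I_0+o(1)).
\]
By the intermediate value theorem we can choose $\varepsilon$, with $0<\alpha<\delta(V)/I_0$, so that $\delta(U_1)=0$. Then $\delta(U_\mu)=(\delta_1+o(1))(1-\mu)$ as $\mu\uparrow1$. The equation $D=0$ reads $\ell(\kappa)^{-1}=\delta(U_\mu)+O(\kappa)$, and implicit differentiation gives the formula for $\partial_\mu\kappa$. The lower eigenvalue is $e$, because $W_\mu\phi=0$.

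\medskip\noindent\emph{Proof of} (b).
Take $\psi=\psi(\kappa,U_\mu)$ and $n=\|\psi\|_2^{-1}$. By \eqref{G} and (a), $\psi$ and $\partial_\mu\psi$ are bounded in $L^2_{-4}$. By \eqref{GZ} and the second expression in \eqref{eig}, they are bounded in $Z$. The first expression in \eqref{eig} and Young's inequality give
\[
\|\psi\|_q+\ell^{-2}\|\partial_\mu\psi\|_q\lesssim\kappa^{-2/q}.
\]
At frequency $\varsigma$, the Fourier transform of $-U_\mu\psi$ equals $\ell^{-1}+O(\min(1,|\varsigma|))$. So, by Plancherel's theorem,
\[
\big\|\psi-(2\pi\ell)^{-1}K_0(\kappa|\cdot|)\big\|_2\lesssim\ell^{1/2}.
\]
This gives the asymptotics of $n$ and the first part of \eqref{shape}. The rest follows from $\partial_\mu n=-n^3(\psi,\partial_\mu\psi)$ and $\|\nabla\chi\|_2^2=-\kappa^2-n^2(U_\mu\psi,\psi)$.

\medskip\noindent\emph{Proof of} (c).
We use the limiting absorption principle for $H_0$ \cite{Ag,JMP,Je}. It says that $(H_0-z)^{-1}$ is bounded in $\mathcal L(L^2_4,L^2_{-4})$ uniformly for nonreal $z$ with $\Re z\ge k_0^2/4$, and that its boundary values satisfy
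\begin{equation}\label{lap}
\|\partial_\lambda^j(H_0-\lambda\mp\im0)^{-1}\|_{L^2_4\to L^2_{-4}}\lesssim\lambda^{-(j+1)/2},\qquad j\le2,\quad\lambda\ge k_0^2/4.
\end{equation}
By a Neumann series the same holds for $H_U$, with smooth dependence on $U$. Elliptic regularity replaces $L^2_{-4}$ by $H^2_{-4}$ for bounded $\lambda$. Finally, $\lim_{\mu\uparrow1}\psi=\psi(0,U_1)=1-\mathcal G(0)U_1\psi(0,U_1)$, which tends to $\psi_0$ in $Z$ as $V\to V_0$.

\medskip\noindent\emph{Proof of} (d).
By \eqref{R}, \eqref{D} and \eqref{lap}, the positive spectrum is absolutely continuous. Its density $\sigma(\lambda)=\pi^{-1}\Im R^+_\mu(\lambda)$ takes values in $\mathcal L(L^2_4,L^2_{-4})$, and we must bound $\int_0^\infty e^{-\im\tau\lambda}\beta(\lambda)\sigma(\lambda)\,d\lambda$. We may assume $\tau\ge2$. After a smooth cutoff, the region $\lambda\ge k_0^2/4$ contributes $O(\tau^{-2})$, by \eqref{lap} and two integrations by parts. This also proves the third bound in \eqref{dec}.

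For $\lambda\le k_0^2$ take $k=-\im\sqrt\lambda$, so that $\ell(k)=\frac1{4\pi}\log\frac1\lambda+\frac\im4$. Write $\delta=\delta(U_\mu)$. The operator $(1+\mathcal G(0)U_\mu)^{-1}\mathcal G(0)$ is real. So \eqref{G}, \eqref{R} and \eqref{D} give
\[
\sigma(\lambda)=\frac{\psi(0,U_\mu)\otimes\psi(0,U_\mu)}{4\pi|1-\delta\ell(k)|^2}+O_2(\lambda^{1/4}).
\]
We always have $|1-\delta\ell(k)|\ge|\ell(k)|\,|\Im\ell(k)^{-1}|=(4|\ell(k)|)^{-1}$. If $\lambda\le\kappa^{5/2}$, then $\delta\Re\ell(k)\ge\frac54\delta\ell(\kappa)\ge\frac65$. Therefore, for $j\le2$,
\[
\|(\lambda\partial_\lambda)^j\sigma(\lambda)\|\lesssim M(\lambda):=
\begin{cases}
1,&\lambda\le\kappa^{5/2},\\
\log^4(1/\lambda),&\kappa^{5/2}<\lambda\le k_0^2.
\end{cases}
\]
A smooth dyadic piece at energy $\lambda$ thus contributes $O(\lambda M(\lambda)\min(1,(\lambda\tau)^{-2}))$. The sum is always $O(\tau^{-1}\log^4\tau)$. It is also $O(\tau^{-1}+\kappa^{-5/2}\ell^4\tau^{-2})$, which is $O(\tau^{-1})$ for $\tau\ge\kappa^{-3}$. This proves \eqref{dec}.

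To obtain \eqref{dec1}, use
\[
e^{-\im\tau H_\mu}P_\mu=P_\mu e^{\im\tau\Delta}-\im\int_0^\tau e^{-\im(\tau-s)H_\mu}P_\mu U_\mu e^{\im s\Delta}\,ds.
\]
We have $\|e^{\im s\Delta}\|_{L^1\cap L^2\to L^2+L^\infty}\lesssim\la s\ra^{-1}$, and $\|P_\mu\|_{L^2+L^\infty\to L^2_{-4}}\lesssim\ell^C$ by (b). The first bound in \eqref{dec} handles the integral. \qed

\section{Diagonalization and proof of Proposition \ref{p:red}}\label{s5}

Let $L=H-\omega$, with $V$ near $V_0$ and $\omega$ near $e_0$. The operator $L+|e_0|\phi\otimes\phi$ commutes with $P$, equals $L$ on $PL^2$, and is coercive on $H^1$. Conjugation by $\la\iota x\ra^{\pm20}$, with $\iota>0$ small, is a small perturbation of its form. So, uniformly in $V$ and $\omega$,
\begin{equation}\label{heat}
\|e^{-sL}P\|_{\mathcal L(L^2_{\pm20})}+s^{1/2}\|e^{-sL}P\|_{L^2_{20}\to H^1_{20}}\lesssim e^{-cs},\qquad\|L^{-1}P\|_{L^2_{20}\to H^2_{20}}\lesssim1.
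\end{equation}

\medskip\noindent\emph{Ground states.}
We seek a real valued $Q=Q_\mu=\varrho\phi+q$ with $q=Pq$. The equations are
\[
q=-(H-\omega)^{-1}PF(Q),\qquad\omega=e+\varrho^{-1}\la F(Q),\phi\ra,\qquad\varrho=(\mu-\|q\|_2^2)^{1/2}.
\]
For small $\alpha$ they are solved by contraction, which gives (a). The function $Q$ is an eigenfunction of $H+g(\varepsilon^2Q^2)$ with eigenvalue near $e_0$. This is the lowest eigenvalue, so $Q>0$.

\medskip\noindent\emph{The linearization.}
Define $Jv=v-\varrho^{-1}\la q,v\ra\phi$ on $PL^2$. Its adjoint for $\la\cdot,\cdot\ra$ is $J^*y=Py-\varrho^{-1}\la y,\phi\ra q$. Set
\[
\mathcal Av=J^*DF(Q)Jv-\varrho^{-3}\la F(Q),\phi\ra\la q,v\ra q.
\]
This $\R$-linear operator is real, and symmetric for $\la\cdot,\cdot\ra$. So $\mathcal Av=Av+B\bar v$, where $A=PAP$ and $B=PBP$ are real, symmetric and complex linear. In $C^1([\frac12,2],\mathcal L(L^2_{-20},L^2_{20}))$ we have $A=3\alpha\mu^2P\phi^4P+o(\alpha)$ and $B=O(\alpha)$.

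We remove $B$ by a Bogoliubov transformation \cite{Be}. What matters is that it differs from the identity by a localized operator; compare the spectral projections in \cite{BP}. Write $L_A=L+A$, where now $\omega=\omega_\mu$.

\begin{lemma}\label{l:ric}
There is a real symmetric $X=PXP\in\mathcal L(L^2_{-20},H^1_{20})$, smooth in $\mu$ and $O(\alpha)$ with its derivatives, which preserves $PH^2$ and solves
\begin{equation}\label{ric}
L_AX+XL_A+B+XBX=0.
\end{equation}
With $C=(1-X^2)^{-1/2}$, we have $C(L_A+XB)C^{-1}=L+W_\mu$ on $PL^2$, where $W_\mu$ is as in Proposition \ref{p:red}.
\end{lemma}

\begin{proof}
By \eqref{heat}, the map
\[
X\mapsto-\int_0^\infty e^{-sL}(B+AX+XA+XBX)e^{-sL}\,ds
\]
is a contraction on a ball of radius $O(\alpha)$ of such operators. Its fixed point is smooth in $\mu$ and continuous in $\varepsilon$. It solves \eqref{ric} in the sense of forms on $PH^2$, and therefore preserves $PH^2$.

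By \eqref{ric}, the commutator
\[
[L,X^2]=(LX+XL)X-X(LX+XL)
\]
is $O(\alpha^2)$ in $\mathcal L(L^2_{-20},L^2_{20})$. Expanding $C$ in powers of $X^2$, we get the same bound for $[L,C]$. Hence
\[
W_\mu=C(A+XB)C^{-1}-[L,C]C^{-1}=A+O(\alpha^2),
\]
and this can be differentiated in $\mu$. Finally, \eqref{ric} gives
\[
(L_A+XB)(1-X^2)=L_A+XL_AX+XB+BX,
\]
which is symmetric. Multiplying by $C$ on both sides, we see that $W_\mu$ is symmetric.
\end{proof}

Define $\mathcal Tw=C(w+X\bar w)$. Its inverse is $\mathcal Sv=C(v-X\bar v)$. Both maps differ from the identity by $O(\alpha)$ operators from $L^2_{-20}$ to $H^1_{20}$. By \eqref{ric},
\begin{equation}\label{conj}
\mathcal T(\im v)=\im\mathcal Sv,\qquad\mathcal T(Lv+\mathcal Av)=C(L_A+XB)(v-X\bar v)=(L+W_\mu)\mathcal Sv.
\end{equation}

\medskip\noindent\emph{The coordinates.}
Put $\Phi(\mu,w)=\tilde\varrho\,\phi+q+(\mathcal T-1)w$, where $\tilde\varrho>0$ is given by
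\[
\tilde\varrho^2=\varrho^2-2\la q,\mathcal Tw\ra-2\la w,(\mathcal T-1)w\ra-\|(\mathcal T-1)w\|_2^2.
\]
This is smooth near $w=0$ in $PL^2_{-20}$. With $v=\mathcal Tw$ we have
\[
\Psi:=e^{\im\theta}u=\Phi(\mu,w)+w=\tilde\varrho\,\phi+q+v,\qquad\|\Psi\|_2^2=\mu+\|w\|_2^2.
\]
The differential of $(\theta,\mu,w)\mapsto u$ at $(0,1,0)$ is within $O(\alpha)$ of the isomorphism $(\theta',\mu',w')\mapsto(-\im\theta'+\mu'/2)\phi+w'$. The inverse function theorem and gauge invariance give (b).

\medskip\noindent\emph{The equations.}
It suffices to derive them for $H^2$ solutions. Their integral forms then extend to $H^1$ solutions by continuous dependence. We have $\im\dot\Psi=(H-\dot\theta)\Psi+F(\Psi)$. The real part of the component along $\phi$ gives $\dot\theta=\omega_\mu+\Theta$, where
\[
\Theta=\tilde\varrho^{-1}\la F(\Psi),\phi\ra-\varrho^{-1}\la F(Q),\phi\ra.
\]
Applying $P$ and subtracting the equation for $q$, we get
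\[
\im\dot v=(L-\Theta)v+\mathcal F-\im\dot\mu\,\partial_\mu q,\qquad\mathcal F:=P(F(\Psi)-F(Q))-\Theta q.
\]
To first order in $w$ we have $\Psi=Q+Jv$ and
\[
\Theta=\varrho^{-1}\la DF(Q)Jv,\phi\ra+\varrho^{-3}\la F(Q),\phi\ra\la q,v\ra.
\]
So the linear part of $\mathcal F$ is $\mathcal Av$. We apply $\mathcal T$ and use \eqref{conj}:
\begin{equation}\label{w}
\im\dot w=(H_\mu-\dot\theta)w+N^0+\im\dot\mu\,\mathcal D+PF(w),
\end{equation}
where
\[
N^0=\mathcal T(\mathcal F-\mathcal Av)-\Theta(\mathcal T^2-1)w-PF(w),\qquad\mathcal D=(\partial_\mu\mathcal S)v-\mathcal S\partial_\mu q.
\]
Since $\mu+\|w\|_2^2$ is conserved, \eqref{w} gives $\dot\mu=-2\Im(N^0+\im\dot\mu\,\mathcal D,w)$. Solving for $\dot\mu$, we obtain \eqref{mod} and \eqref{zeta} with
\[
N=N^0-\frac{2\im\,\Im(N^0,w)}{1+2\la\mathcal D,w\ra}\,\mathcal D.
\]
The maps $\Theta$, $N^0$ and $\mathcal D$ are real, hence so is $N$.

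We check the regularity. The only term of $N$ which is not visibly localized is
\[
P(F(w+\Phi)-F(w))=P\int_0^1DF(w+s\Phi)\Phi\,ds.
\]
Each derivative of order at most six of the integrand, with respect to $(w,\Phi)\in Z\times H^1_{20}$, is bounded pointwise by a sum of products. Each product has at least one factor from $H^1_{20}$ and at most ten factors from $Z$. Since $H^1_{20}\subset L^s_{20}$ for $2\le s<\infty$, H\"older's inequality puts these products in $L^2_4$. The same count shows that $F$ is $C^5$ from $Z$ to $L^2_{-20}$. Thus $N$ and $\Theta$ are $C^5$, which proves (c).

Finally, $q$, $\mathcal T-1$ and the Taylor coefficients of $\Theta$ and $\tilde\varrho-\varrho$ are $O(\alpha)$, and $N-N^0$ is cubic in $w$. Therefore
\[
N_2(\mu;w)=\tfrac12PD^2F(Q)(w,w)+O(\alpha^2).
\]
Every term of $N_2$ either is bounded on $L^2_{-20}$, or contains the factor $D^2F(Q)=O(\alpha\la x\ra^{-60})$. So this identity holds for quadratic maps $PL^4_{-4}\to L^2_4$. The quadratic part of $|Q+w|^4(Q+w)$ is $Q^3(3w^2+6|w|^2+\bar w^2)$, and \eqref{N2} follows. \qed

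\appendix
\section{Proof of Proposition \ref{p:ex}}\label{app}

For a radial potential, let $y_E$ be the solution of $y''+y'/r=(V-E)y$ which is regular at $r=0$, with a value at $0$ independent of $E$. For real radial $G$ and $E>0$, the quantity $\Im((H-E-\im0)^{-1}G,G)$ is a positive multiple of $(\int Gy_E\,r\,dr)^2$. So, if $e_0=-k^2$, Assumption \ref{a2} reads
\begin{equation}\label{I}
\int_0^\infty y_{-k^2}^3\,y_0^2\,y_{k^2}\,r\,dr\ne0.
\end{equation}
We first arrange \eqref{I} with a shallow well. Then we create the resonance by a distant perturbation.

\medskip\noindent\emph{Step 1.}
Take a radial $0\le h\in C_c^\infty(|x|<1)$, $h\ne0$, and set $V_1=-sh$. For small $s>0$, the operator $-\Delta+V_1$ has exactly one negative eigenvalue $-k^2$, and $k\to0$ as $s\to0$ \cite{Sim}. Normalize the $y_E$ so that $y_{-k^2}=K_0(kr)$ for $r\ge1$. Let $J_0,\mathsf Y_0$ be the Bessel functions, and put
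\[
r_0=2e^{-\gamma_E},\qquad\mathsf L(r)=\log(r_0/r),\qquad\mathsf B(r)=-\tfrac\pi2\mathsf Y_0(r).
\]
On $[0,1]$ the three functions in \eqref{I} are positive and $O(\log\frac1k)$. They differ by $O(k^2\log\frac1k)$ in $C^1([0,1])$. The Cauchy data at $r=1$ of $K_0(kr)$, $\mathsf L(kr)$ and $\mathsf B(kr)$ also differ by $O(k^2\log\frac1k)$. Hence, for $r\ge1$,
\[
y_0=(1+O(k))\mathsf L(kr)+O(k),\qquad y_{k^2}=(1+O(k))\mathsf B(kr)+O(k)J_0(kr),
\]
with coefficients independent of $r$. So $k^2$ times the integral in \eqref{I} converges to
\[
I=\int_0^\infty K_0^3\,\mathsf L^2\,\mathsf B\,r\,dr.
\]

We show that $I>0$, using standard facts from \cite{Wa}. With $h_j=\sum_{i\le j}1/i$,
\[
K_0=\sum_{j\ge0}(\mathsf L+h_j)\frac{(r^2/4)^j}{(j!)^2},\qquad\mathsf B=\sum_{j\ge0}(-1)^j(\mathsf L+h_j)\frac{(r^2/4)^j}{(j!)^2}.
\]
Note that $0.8<\mathsf L(\frac12)<0.81$. For $r\le\frac12$ we get $K_0\ge\mathsf L$ and $\mathsf B\ge\frac{15}{16}\mathsf L-\frac1{16}\ge0.85\,\mathsf L$. Also
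\[
\int_0^{r_0}\mathsf L^6r\,dr=\frac{6!}{2^7}r_0^2>7,\qquad\int_{1/2}^{r_0}\mathsf L^6r\,dr<0.2.
\]
So the interval $(0,\frac12)$ contributes more than $5$ to $I$. For $r\ge\frac12$ we have $K_0\le\sqrt{\pi/(2r)}\,e^{-r}$, $|\mathsf B|\le\sqrt{\pi/(2r)}$ and $\mathsf L^2\le2r$. This range contributes at most $\frac{\pi^2}6e^{-3/2}<1$ in absolute value. Hence $I>0$. We fix $s$ so small that \eqref{I} holds for $V_1$ and $r^2|V_1|\le\frac12$.

\medskip\noindent\emph{Step 2.}
The function $y_0$ has exactly one zero $r_1>1$, and $y_0=-c\log(r/r_1)$ for $r\ge1$, with $c>0$. Take a smooth $\vartheta:\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For large $A$, define $\psi_A=y_0$ for $r\le A$, and
\[
r\psi_A'=-c\,\vartheta(\log(r/A))\quad\text{for }r\ge A.
\]
Then $\psi_A$ has exactly one zero, $|\psi_A|\le|y_0|$, and $\psi_A$ is a nonzero constant for large $r$. It solves $(-\Delta+V_A)\psi_A=0$, where
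\[
V_A=V_1+\mathbf 1_{r\ge A}\frac{\Delta\psi_A}{\psi_A}\in C_c^\infty,\qquad|V_A-V_1|\lesssim\frac{\mathbf 1_{r\ge A}}{r^2\log A}.
\]
By Sturm's oscillation theorem, $-\Delta+V_A$ has exactly one negative eigenvalue on radial functions. In a sector of angular momentum $l\ne0$ we have $V_A+l^2/r^2\ge1/(2r^2)$. So there is no negative eigenvalue there. Moreover, the regular solution $y$ at energy zero in such a sector has $ry'$ positive and increasing, so it is unbounded. Thus $V_A$ satisfies Assumption \ref{a1}.

As $A\to\infty$, the eigenvalue and the ground state of $V_A$ converge to those of $V_1$. Since $r^2|V_A|\le\frac12$, the ground states decay exponentially and the solutions $y_{k^2}$ are bounded, uniformly in $A$. The latter also converge locally uniformly. By dominated convergence, \eqref{I} holds for $V_0=V_A$ when $A$ is large. \qed

\end{document}
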